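\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[The sharp bound on the logarithmic exchange energy]
{The sharp Lieb--Oxford bound on the exchange energy of logarithmic
interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the exchange energy of Slater determinants and ask whether
the best bound in terms of the density is the one for a single
orbital. We prove that this is so, for every number of particles, if
the interaction is logarithmic and the dimension is at most eight.
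This includes the Coulomb interaction in the plane. The bound is a
limiting case of a family of Hardy--Littlewood--Sobolev inequalities
for orthonormal functions, which we establish with Lieb's sharp
constants and with all cases of equality. The corresponding
conjecture for the three dimensional Coulomb interaction is not
settled here.
\end{abstract}

\maketitle

\section{Model and results}

Fermions avoid each other, and this lowers their repulsion below that
of a classical charge cloud of the same density. For a Slater
determinant the gain is called the exchange energy. Bounds on it which
involve only the density are of interest in density functional theory,
where they are imposed as constraints on approximate functionals.

Let $u_1,\dots,u_N$ be orthonormal in $L^2(\RR^d;\CC^q)$, where $q$ is
the number of spin states. The density matrix and the density of their
determinant are
\[
\gamma(x,y):=\sum_{j=1}^N u_j(x)u_j(y)^*\,,\qquad
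\rho(x):=\sum_{j=1}^N|u_j(x)|^2\,.
\]
We write $|\gamma(x,y)|$ for the Hilbert--Schmidt norm of this
$q\times q$ matrix. For a pair interaction $v$ the exchange energy is
$-X_v$, where
\begin{equation}\label{e-X}
X_v:=\frac12\iint|\gamma(x,y)|^2\,v(x-y)\dd x\dd y\,.
\end{equation}

Most of the literature concerns $d=3$ and $v(x)=|x|^{-1}$. The
inequality of Lieb and Oxford \cite{LO81} gives
$X_v\le C\int\rho^{4/3}$ with $C$ independent of $N$. For $N=1$ the
best constant is $1.091817\ldots$, see \cite{GBH80}, \cite{LO81}.
Perdew, Ruzsinszky, Sun and Burke \cite{PRSB14} conjectured that this
one-orbital constant is valid for all $N$, cf.~also \cite{PS22},
\cite{C23}. The conjectured bound is built into the SCAN functional
\cite{SRP15}. Lewin, Lieb and Seiringer \cite{LLS22} obtained
$C=1.2490$. Very recently Li \cite{Li26} reached $C=1.091840$ by a
computer-assisted argument, and he proved the conjecture for $N=2$.

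The same question can be asked in each dimension, for each Riesz
interaction $|x|^{-s}$ and for the interaction $-\log|x|$, which is the
Coulomb potential if $d=2$. To our knowledge it has not been answered
for arbitrary $N$ in any of these cases. Our purpose is to answer it
for the logarithmic interaction.

Let us first recall what is known for a single orbital. There the
question is about the Hardy--Littlewood--Sobolev (HLS) inequality. Its
sharp conformally invariant form is due to Lieb \cite{Lie83}, the
logarithmic form to Carlen and Loss \cite{CL92} and Beckner
\cite{Bec93}, and the reversed form for growing kernels to Dou and Zhu
\cite{DZ15}. Proofs of Lieb's inequality without rearrangements were
given in \cite{FL12} and, for the Newton kernel, in \cite{CCL10}. These
arguments treat one function at a time and do not respect
orthogonality constraints. For the kinetic energy the step from one
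function to many, with no loss in the constant, is the subject of the
Lieb--Thirring conjecture. It was recently carried out in one dimension
\cite{RS26}, \cite{Ope26} and for small exponents in two dimensions
\cite{FI26}.

\begin{itemize}
\item
Our main result (see Theorem~\ref{t-main}) is that for $d\le8$ and
$v(x)=-\log|x|$ the one-orbital constant is valid for all $N$. For the
Coulomb interaction in the plane it reads
\[
X_v\le\frac14\int_{\RR^2}\rho\log\rho\dd x+\frac{1+\log\pi}{4}\,N\,.
\]
The constant is optimal for each $N$, and the inequality is strict if
$N\ge2$.
\end{itemize}
On the way we obtain, again for $d\le 8$,
\begin{itemize}
\item
a comparison inequality for conformal Riesz operators of different
orders, valid for an arbitrary conformal factor,
\item
the sharp HLS and reversed HLS inequalities for orthonormal functions,
for all exponents,
\item
explicit bounds on the exchange energy of all Riesz interactions, which
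are optimal up to $O(s^2)$ as $s\to0$.
\end{itemize}

We use that the kernel $|\gamma(x,y)|^2$ is both non-negative and
positive definite. The idea of exploiting these two properties together
for the exchange energy is due to Li \cite{Li26}, who found an auxiliary
kernel by semidefinite programming. It resembles the linear programming
bounds for sphere packings \cite{CE03}. What is new here is an exact
auxiliary kernel. It is an average of unitary operators, so that its
norm needs no estimate, and a shift of contour compares it with the
interaction.
\medskip

Section~\ref{s-operators} introduces these unitary operators and the
analytic family to which they belong. The comparison inequality is
proved in Section~\ref{s-comparison}. In Section~\ref{s-main} we turn
to Slater determinants and state our results precisely. Their proofs
occupy Section~\ref{s-remainder}, where the inequalities are derived
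with a remainder, and Section~\ref{s-equality}, where we determine when
the remainder vanishes. Section~\ref{s-outlook} describes what remains
open. A positivity lemma, which is the source of the restriction
$d\le8$, is proved in Appendix~\ref{s-appendix}.

\section{Conformal Riesz operators}\label{s-operators}

Throughout we set $\beta:=d/2$. The scalar product $(\cdot,\cdot)$ of
$L^2:=L^2(\RR^d)$ is linear in the second entry, $\|\cdot\|$ is its
norm, and $\hat f$ is the unitary Fourier transform of $f$. The area of
the unit sphere $\Sp^d\subset\RR^{d+1}$ is
\begin{equation}\label{e-area}
|\Sp^d|=(4\pi)^\beta\,\Gamma(\beta)/\Gamma(2\beta)\,.
\end{equation}

In this section and the next, $\omega\colon\RR^d\to\,]0,\infty[$ is an
arbitrary measurable function. We put
\[
z(x,y):=\tfrac14\,\omega(x)\omega(y)|x-y|^2\,,\qquad
E_n:=\{x\mid |x|\le n,\ n^{-1}\le\omega(x)\le n\}\,.
\]
The sets $E_n$ increase to $\RR^d$.

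\begin{dfn}\label{d-K}
For $\re w>0$ and $x\neq y$ let
\begin{equation}\label{e-kernel}
k_w(x,y):=\frac{\Gamma(\beta+w)}{(4\pi)^\beta\,\Gamma(w)}\,
\big(\omega(x)\omega(y)\big)^\beta\,z(x,y)^{w-\beta}\,.
\end{equation}
Whenever the integral converges absolutely we write
\[
(f,K_wg):=\iint\overline{f(x)}\,k_w(x,y)\,g(y)\dd x\dd y\,.
\]
For $\nu\in\RR$ we define an operator on $L^2$ by
\begin{equation}\label{e-U}
U_\nu:=\frac{\Gamma(\beta+i\nu)}{\Gamma(\beta-i\nu)}\,
\omega^{i\nu}(-\Delta)^{-i\nu}\omega^{i\nu}\,.
\end{equation}
\end{dfn}

The kernel $k_w$ is positive for real $w>0$. Each factor in
\eqref{e-U} is unitary and strongly continuous in $\nu$. Hence the same
is true of $U_\nu$, no matter how rough $\omega$ is.

\begin{rem}\label{r-sphere}
These are the intertwining operators of Knapp and Stein \cite{KS71} for
the conformal group, written in the metric $\omega^2\mathrm{d}x^2$.
Their normalization is adapted to the round sphere, i.e.~to
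$\omega(x)=2/(1+|x|^2)$. Under stereographic projection
$\omega^d\mathrm{d}x$ then becomes the surface measure, and
$z=\sin^2(\theta/2)$, where $\theta$ is the angle between the two
points. For independent uniformly distributed points $z$ has a density
proportional to $(z(1-z))^{\beta-1}$ on $[0,1]$. Therefore the mean of
$z^{w-\beta}$ equals
$\Gamma(w)\Gamma(2\beta)/(\Gamma(\beta+w)\Gamma(\beta))$. In view of
\eqref{e-area} the unit vector $f=|\Sp^d|^{-1/2}\omega^\beta$ satisfies
\begin{equation}\label{e-sphere}
(f,K_wf)=1\qquad\text{for all }w>0\,.
\end{equation}
\end{rem}

The next lemma says that the $U_\nu$ are the boundary values of the
family $K_w$.

\begin{lem}\label{l-analytic}
Let $f,g\in L^2$ vanish outside some $E_n$.

\noindent (i) The function $w\mapsto(f,K_wg)$ is analytic for
$\re w>0$. If $0<\re w<\beta$, then
\begin{equation}\label{e-fourier}
(f,K_wg)=\frac{\Gamma(\beta+w)}{\Gamma(\beta-w)}
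\int\overline{\widehat{\omega^{\bar w}f}(k)}\;
\widehat{\omega^wg}(k)\,|k|^{-2w}\dd k\,.
\end{equation}

\noindent (ii) It extends continuously to $\re w\ge0$, with the value
$(f,U_\nu g)$ at $w=i\nu$.

\noindent (iii) For each $c>0$ it is $O\big((1+|w|)^\beta\big)$ in the
strip $0\le\re w\le c$.
\end{lem}

\begin{proof}
We can rewrite \eqref{e-kernel} as
\[
k_w(x,y)=\frac{\Gamma(\beta+w)}{4^w\pi^\beta\,\Gamma(w)}\,
\omega(x)^w\,|x-y|^{2w-d}\,\omega(y)^w\,.
\]
On $E_n$ the function $\log\omega$ is bounded, and $|x|^{2\re w-d}$ is
integrable on bounded sets. By Young's inequality the integral defining
$(f,K_wg)$ converges absolutely, with a majorant which is locally
uniform in $w$. This gives analyticity. Together with Stirling's
formula it also gives the bound in (iii) for $\beta/2\le\re w\le c$.

For real $0<w<\beta$ the operator $(-\Delta)^{-w}$ has the kernel
\[
\frac{\Gamma(\beta-w)}{4^w\pi^\beta\,\Gamma(w)}\,|x-y|^{2w-d}\,,
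\]
see \cite[Sections 5.9 and 5.10]{LL01}. Thus \eqref{e-fourier} holds
for such $w$. Since $E_n$ is bounded, the maps
$w\mapsto\widehat{\omega^wg}$ and
$w\mapsto\overline{\widehat{\omega^{\bar w}f}}$ are entire with values
in $L^2\cap L^\infty$, and they are bounded on vertical strips. We use
the $L^\infty$ norm for $|k|\le1$ and the $L^2$ norm for $|k|>1$. It
follows that the integral in \eqref{e-fourier} is analytic for
$0<\re w<\beta$, and that it is continuous and bounded for
$0\le\re w\le\beta/2$. This proves (i) and (ii). In the last strip
Stirling's formula bounds the prefactor in \eqref{e-fourier} by a
multiple of $(1+|w|)^{2\re w}\le(1+|w|)^\beta$, which completes (iii).
\end{proof}

\section{A comparison inequality for different orders}
\label{s-comparison}

In this section we compare $K_a$ with $K_b$ for $0<a<b$. We do not
compare them as operators, but test them against the following
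objects.

\begin{dfn}\label{d-admissible}
A finite family $f_1,\dots,f_M\in L^2$ is called \emph{admissible} if
\[
\Pi(x,y):=\sum_{m=1}^M\overline{f_m(x)}f_m(y)\ge0
\quad\text{for almost all }(x,y)\,.
\]
For such a family and $w>0$ we set
\[
h(w):=\iint\Pi(x,y)\,k_w(x,y)\dd x\dd y\in[0,\infty]\,.
\]
\end{dfn}

The individual functions $f_m$ need not have a sign. For $a,b>0$
consider the strictly positive probability density
\[
p_{a,b}(\nu):=\frac{ab(a+b)}{\pi(\nu^2+a^2)(\nu^2+b^2)}
\]
on $\RR$, and put
\[
\tau_{a,b}:=\sum_m\int p_{a,b}(\nu)\,\re(f_m,U_\nu f_m)\dd\nu\,.
\]
This quantity is symmetric and continuous in $(a,b)$. Since $U_\nu$ is
unitary,
\begin{equation}\label{e-tau}
\tau_{a,b}=\sum_m\|f_m\|^2
-\frac12\sum_m\int p_{a,b}(\nu)\,\|U_\nu f_m-f_m\|^2\dd\nu\,.
\end{equation}

\begin{thm}\label{t-comparison}
Let $d\le8$ and $0<a<b$. Every admissible family satisfies
\begin{equation}\label{e-comparison}
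h(a)\le\frac ab\,h(b)+\Big(1-\frac ab\Big)\,\tau_{a,b}\,.
\end{equation}
\end{thm}

As in Stein's interpolation theorem \cite{Ste56}, we use an analytic
family with unitary boundary values. The three lines lemma is replaced
by a residue computation in which the error term has a sign. This sign
comes from the following lemma, proved in Appendix~\ref{s-appendix}.

\begin{lem}\label{l-positive}
Let $0<\beta\le4$, $0<a<b<c$, $\epsilon>0$ and
\[
F(w):=\frac{\Gamma(\beta+w)}
{\Gamma(w)\,(w^2-a^2)(w^2-b^2)(1+\epsilon w)^2}\,.
\]
Then $\nu\mapsto F(c+i\nu)$ is integrable, and
\begin{equation}\label{e-positive}
\int_\RR F(c+i\nu)\,\ee^{i\nu t}\dd\nu\ge0
\qquad\text{for all }t\in\RR\,.
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{t-comparison}]
Suppose first that all $f_m$ vanish outside some $E_n$. By
Lemma~\ref{l-analytic} the function $h(w)=\sum_m(f_m,K_wf_m)$ is then
analytic for $\re w>0$ and continuous for $\re w\ge0$, with
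$h(i\nu)=\sum_m(f_m,U_\nu f_m)$. Fix $c>b$ and $\epsilon>0$, and set
\[
Q(w):=\frac{1}{(w^2-a^2)(w^2-b^2)(1+\epsilon w)^2}\,,\qquad
T_r:=\frac1{2\pi}\int_\RR (Qh)(r+i\nu)\dd\nu
\]
for $r\in\{0,c\}$. As $\beta\le4$, we have $Q(w)h(w)=O(|w|^{-2})$ at
infinity in the strip $0\le\re w\le c$. The only poles of $Q$ in this
strip are $a$ and $b$. The residue theorem gives
\begin{equation}\label{e-residue}
T_c-T_0=\frac1{2(b^2-a^2)}
\left(\frac{h(b)}{b(1+\epsilon b)^2}
-\frac{h(a)}{a(1+\epsilon a)^2}\right).
\end{equation}

We insert \eqref{e-kernel} into $T_c$. Since $h(c)<\infty$ and
$F(c+i\,\cdot)$ is integrable, Fubini's theorem applies and yields
\[
T_c=\iint\frac{\Pi(x,y)\,(\omega(x)\omega(y))^\beta\,z^{c-\beta}}
{2\pi\,(4\pi)^\beta}
\left(\int_\RR F(c+i\nu)\,\ee^{i\nu\log z}\dd\nu\right)\mathrm{d}x\dd y\,,
\]
where $z=z(x,y)$. By admissibility and \eqref{e-positive} we have
$T_c\ge0$. Taking real parts in \eqref{e-residue} we obtain
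\[
\frac{h(a)}{a(1+\epsilon a)^2}-\frac{h(b)}{b(1+\epsilon b)^2}
\le2(b^2-a^2)\re T_0
=\frac{b-a}{ab}\int p_{a,b}(\nu)\,
\re\frac{h(i\nu)}{(1+i\epsilon\nu)^2}\dd\nu\,.
\]
The function $h(i\nu)$ is bounded. We let $\epsilon\to0$ by dominated
convergence and multiply by $a$. This gives \eqref{e-comparison}.

For a general admissible family we apply this to the functions
$1_{E_n}f_m$, which are again admissible, and let $n\to\infty$. The
terms $h(a)$ and $h(b)$ converge by monotone convergence. The term
$\tau_{a,b}$ converges because $1_{E_n}f_m\to f_m$ in $L^2$.
\end{proof}

Dropping the last term of \eqref{e-tau} we arrive at

\begin{cor}\label{c-monotone}
For $d\le8$ and any admissible family the function
\[
w\mapsto\frac1w\Big(h(w)-\sum_m\|f_m\|^2\Big)
\]
is non-decreasing on $]0,\infty[$.
\end{cor}

\section{Bounds on the exchange energy of Slater determinants}
\label{s-main}

We return to orthonormal functions $u_1,\dots,u_N\in L^2(\RR^d;\CC^q)$,
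with arbitrary $N,q\ge1$. The Cauchy--Schwarz inequality and
orthonormality give
\begin{equation}\label{e-hole}
|\gamma(x,y)|^2\le\rho(x)\rho(y)\,,\qquad
\int|\gamma(x,y)|^2\dd y=\rho(x)\,,\qquad \int\rho\dd x=N\,.
\end{equation}
All integrals containing $\gamma$ or $\rho$ are understood to be taken
over the set $\Omega:=\{\rho>0\}$.

For $-\infty<s<d$ define
\[
I_s:=\iint\frac{|\gamma(x,y)|^2}
{(\rho(x)\rho(y))^{s/(2d)}\,|x-y|^s}\dd x\dd y
\]
and
\[
L_{d,s}:=\pi^{s/2}\,\frac{\Gamma((d-s)/2)}{\Gamma(d-s/2)}
\left(\frac{\Gamma(d)}{\Gamma(d/2)}\right)^{1-s/d}.
\]
If $N=1$, then $I_s=\iint g(x)g(y)|x-y|^{-s}\dd x\dd y$, where
$g=\rho^{1-s/(2d)}$ is a general non-negative function with
$\int g^{2d/(2d-s)}=1$. For $0<s<d$ Lieb's theorem \cite{Lie83},
\cite[Theorem 4.3]{LL01} states that this integral is at most
$L_{d,s}$, with equality if and only if
\begin{equation}\label{e-bubble}
\rho(x)=\frac1{|\Sp^d|}
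\left(\frac{2\delta}{\delta^2+|x-x_0|^2}\right)^d
\quad\text{for some }\delta>0,\ x_0\in\RR^d\,.
\end{equation}
Of this theorem we shall use only the description of the optimizers,
and only in Proposition~\ref{p-fixed}.

Note that $L_{d,0}=1$. With $\psi=\Gamma'/\Gamma$ we set
\[
A_d:=\frac{\mathrm d}{\mathrm ds}L_{d,s}\Big|_{s=0}
=\frac{\log\pi+\psi(d)-\psi(d/2)}2
-\frac1d\log\frac{\Gamma(d)}{\Gamma(d/2)}\,.
\]
In particular $A_2=(1+\log\pi)/2$. We can now state the main result.

\begin{thm}\label{t-main}
Let $1\le d\le8$ and let $u_1,\dots,u_N$ be orthonormal in
$L^2(\RR^d;\CC^q)$.

\noindent (i) If $\rho\log\rho$ and $\rho\log(1+|x|^2)$ are integrable,
then
\begin{equation}\label{e-log}
\iint|\gamma(x,y)|^2\log\frac1{|x-y|}\dd x\dd y
\le\frac1d\int\rho\log\rho\dd x+A_d\,N\,,
\end{equation}
and the integral on the left converges absolutely.

\noindent (ii) With no further assumption on $\rho$ we have
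\begin{equation}\label{e-HLS}
I_s\le L_{d,s}\,N\quad\text{for }0<s<d\,,\qquad
I_s\ge L_{d,s}\,N\quad\text{for }s<0\,.
\end{equation}

\noindent (iii) For each fixed $N$ the constants $A_d$ and $L_{d,s}$
are optimal. In each of these inequalities equality holds if and only
if $N=1$ and $\rho$ is of the form \eqref{e-bubble}.
\end{thm}

For the Riesz interaction $v(x)=|x|^{-s}$, $0<s<d$, let $C_{d,s}$ be
the smallest constant such that
\[
X_v\le C_{d,s}\int\rho^{1+s/d}\dd x
\]
for all determinants, and let $C^{(1)}_{d,s}$ be the smallest constant
for $N=1$. The conjecture of \cite{PRSB14} says that
$C_{3,1}=C^{(1)}_{3,1}$. Our method gives the following information on
these numbers.

\begin{thm}\label{t-riesz}
Let $1\le d\le8$ and $0<s<d$. Then
\[
C^{(1)}_{d,s}\le C_{d,s}\le\tfrac12L_{d,s}\,.
\]
As $s\to0$, all three quantities are equal to
$\frac12(1+A_ds)+O(s^2)$.
\end{thm}

Both theorems are proved at the end of Section~\ref{s-equality}.

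\section{Estimates with a remainder}\label{s-remainder}

From now on $d\le8$.

\subsection{Choice of the conformal factor and of the family}
We let the density determine the metric. Put
\begin{equation}\label{e-omega}
\omega:=\big(|\Sp^d|\,\rho\big)^{1/d}\ \text{ on }\Omega\,,\qquad
\omega:=1\ \text{ on }\RR^d\setminus\Omega\,,
\end{equation}
and abbreviate
\[
\zeta(x,y):=(\rho(x)\rho(y))^{1/(2d)}\,|x-y|\,.
\]
On $\Omega\times\Omega$ we have $z=\frac14|\Sp^d|^{2/d}\zeta^2$.
Inserting this and \eqref{e-area} into \eqref{e-kernel} we find, for
all $s<d$,
\begin{equation}\label{e-kernelrho}
k_{\beta-s/2}(x,y)=L_{d,s}^{-1}\,\sqrt{\rho(x)\rho(y)}\;
\zeta(x,y)^{-s}\,,\qquad x,y\in\Omega\,.
\end{equation}
For $1\le j,l\le N$ define
\begin{equation}\label{e-family}
f_{jl}(x):=\frac{u_j(x)^*u_l(x)}{\sqrt{\rho(x)}}\ \text{ on }\Omega\,,
\qquad f_{jl}:=0\ \text{ on }\RR^d\setminus\Omega\,.
\end{equation}

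\begin{lem}\label{l-family}
The family \eqref{e-family} is admissible. It satisfies
\[
\sum_{j,l}|f_{jl}|^2\le\rho\,,\qquad\sum_jf_{jj}=\sqrt\rho\,,\qquad
h(\beta-s/2)=I_s/L_{d,s}\quad\text{for }s<d\,.
\]
In particular $h(\beta)=N$.
\end{lem}

\begin{proof}
Writing out the spin components $u_{j\sigma}$ we get
\[
\sum_{j,l}\overline{u_j(x)^*u_l(x)}\;u_j(y)^*u_l(y)
=\sum_{\sigma,\sigma'}
\Big|\sum_ju_{j\sigma}(x)\overline{u_{j\sigma'}(y)}\Big|^2
=|\gamma(x,y)|^2\,.
\]
Hence $\Pi(x,y)=|\gamma(x,y)|^2/\sqrt{\rho(x)\rho(y)}\ge0$ on
$\Omega\times\Omega$, and $\Pi=0$ elsewhere. The first relation follows
from $|u_j^*u_l|\le|u_j||u_l|$, the second from the definition of
$\rho$, and the third from \eqref{e-kernelrho}. Finally $I_0=N$ by
\eqref{e-hole}.
\end{proof}

For $s<d$ we introduce the remainder
\[
R_s:=N-\tau_{\beta-s/2,\,\beta}\,,
\]
computed with the family \eqref{e-family}. It is continuous in $s$, and
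by \eqref{e-tau} and Lemma~\ref{l-family}
\begin{equation}\label{e-R}
R_s\ge\frac12\sum_{j,l}\int p_{\beta-s/2,\,\beta}(\nu)\,
\|U_\nu f_{jl}-f_{jl}\|^2\dd\nu\ge0\,.
\end{equation}

\subsection{Power kernels}

\begin{prp}\label{p-power}
We have
\[
I_s\le L_{d,s}\Big(N-\frac sd\,R_s\Big)\quad\text{for }0<s<d\,,
\qquad
I_s\ge L_{d,s}\Big(N+\frac{|s|}d\,R_s\Big)\quad\text{for }s<0\,.
\]
\end{prp}

\begin{proof}
Put $w=\beta-s/2$, so that $w/\beta=1-s/d$. If $s>0$, we apply
Theorem~\ref{t-comparison} with $a=w$ and $b=\beta$ and obtain
\[
h(w)\le\Big(1-\frac sd\Big)N+\frac sd\,(N-R_s)=N-\frac sd\,R_s\,.
\]
If $s<0$, we take $a=\beta$ and $b=w$. After multiplication by
$w/\beta$ inequality \eqref{e-comparison} reads
\[
\Big(1+\frac{|s|}d\Big)N\le h(w)+\frac{|s|}d\,(N-R_s)\,.
\]
In both cases the claim follows from $h(w)=I_s/L_{d,s}$.
\end{proof}

\subsection{The logarithmic kernel}

\begin{prp}\label{p-log}
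Under the assumptions of Theorem~\ref{t-main}\,(i) the left side of
\eqref{e-log} converges absolutely, and
\[
\iint|\gamma(x,y)|^2\log\frac1{|x-y|}\dd x\dd y
\le\frac1d\int\rho\log\rho\dd x+A_dN-\frac{R_0}d\,.
\]
\end{prp}

\begin{proof}
In this proof integrability refers to the measure
$|\gamma(x,y)|^2\dd x\dd y$. By \eqref{e-hole} both of its marginals
are equal to $\rho$, so $\log\rho(x)$ and $\log\rho(y)$ are integrable.
The positive part of $\log|x-y|$ is integrable, since
$|x-y|^2\le(1+|x|^2)(1+|y|^2)$. The negative part of $\log\zeta$ is at
most $\zeta^{-s}/s$ for $0<s<d$, and this is integrable by
Proposition~\ref{p-power}. Hence $\log\zeta$ and $\log|x-y|$ are both
integrable, and
\[
\Lambda:=-\iint|\gamma|^2\log\zeta\dd x\dd y
=\iint|\gamma|^2\log\frac1{|x-y|}\dd x\dd y
-\frac1d\int\rho\log\rho\dd x\,.
\]
From $\zeta^{-s}\ge1-s\log\zeta$ we get $I_s\ge N+s\Lambda$. For
$0<s<d$ Proposition~\ref{p-power} therefore implies
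\[
\Lambda\le\frac{L_{d,s}-1}s\,N-L_{d,s}\,\frac{R_s}d\,.
\]
The right side tends to $A_dN-R_0/d$ as $s\to0$.
\end{proof}

\section{Vanishing of the remainder}\label{s-equality}

We keep the choice \eqref{e-omega} of $\omega$. If $R_s=0$, then by
\eqref{e-R} the operators $U_\nu$ fix all $f_{jl}$, and hence they fix
$\sqrt\rho$. We will continue this information analytically from the
imaginary axis to $w=\beta$, where it determines $N$. For this we need
a bound on $K_w$ which does not depend on the cutoff $E_n$.

\subsection{A uniform bound near the imaginary axis}

\begin{lem}\label{l-uniform}
Let $f,g\in L^2$ vanish outside $\Omega$.

\noindent (i) For $0<t\le\beta$ we have $(|f|,K_t|f|)\le N\|f\|^2$.

\noindent (ii) If $f$ and $g$ also vanish outside some $E_n$, and
$w=t+i\nu$ with $0\le t\le\beta/2$, then
\[
|(f,K_wg)|\le N\,\frac{\Gamma(\beta-t)}{\Gamma(\beta+t)}
\left|\frac{\Gamma(\beta+w)}{\Gamma(\beta-w)}\right|\|f\|\,\|g\|\,.
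\]
\end{lem}

\begin{proof}
(i) The family consisting of the single function $|f|$ is admissible.
By \eqref{e-kernelrho} it has
$h(\beta)=(\int|f|\sqrt\rho\dd x)^2\le N\|f\|^2$. Moreover
$\tau_{t,\beta}\le\|f\|^2\le N\|f\|^2$. For $t<\beta$ the claim now
follows from Theorem~\ref{t-comparison} with $a=t$ and $b=\beta$.

\noindent (ii) For $t=0$ this follows from the unitarity of $U_\nu$.
For $t>0$ part (i) and \eqref{e-fourier} give
\[
\int|\widehat{\omega^tf}(k)|^2|k|^{-2t}\dd k
\le N\,\frac{\Gamma(\beta-t)}{\Gamma(\beta+t)}\,\|f\|^2\,.
\]
We use this for $\omega^{-i\nu}f$ and $\omega^{i\nu}g$ and apply the
Cauchy--Schwarz inequality to the integral in \eqref{e-fourier}.
\end{proof}

\subsection{Fixed vectors}

\begin{prp}\label{p-fixed}
Suppose that $R_s=0$ for some $s<d$. Then $N=1$ and $\rho$ is of the
form \eqref{e-bubble}.
\end{prp}

\begin{proof}
The integrand in \eqref{e-R} is continuous in $\nu$, and
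$p_{\beta-s/2,\beta}>0$. Hence $U_\nu f_{jl}=f_{jl}$ for all $\nu,j,l$.
By Lemma~\ref{l-family} the function $\phi:=\sqrt\rho$ satisfies
$U_\nu\phi=\phi$ for all $\nu$.

Set $G(w):=(\phi,K_w\phi)$. By Lemma~\ref{l-uniform}\,(i) this integral
converges absolutely for $0<\re w\le\beta$. If $0<t\le\re w\le\beta$,
then $|z^{w-\beta}|\le1+z^{t-\beta}$. So by dominated convergence $G$
is analytic for $0<\re w<\beta$ and continuous for $0<\re w\le\beta$.

Let $\phi_n:=1_{E_n}\phi$ and $G_n(w):=(\phi_n,K_w\phi_n)$. By
Lemma~\ref{l-analytic} the $G_n$ are continuous on the closed strip
$0\le\re w\le\beta/2$. Since $\phi_n\to\phi$ in $L^2$,
Lemma~\ref{l-uniform}\,(ii) shows that they converge locally uniformly
on this strip. For $\re w>0$ the limit is $G(w)$, again by dominated
convergence. At $w=i\nu$ it is $(\phi,U_\nu\phi)=N$. Thus $G-N$ extends
continuously to the imaginary axis and vanishes there. The reflection
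principle and the identity theorem give
\[
G(w)=N\qquad\text{for }0<\re w\le\beta\,.
\]

On the other hand $G(\beta)=(\int\rho\dd x)^2=N^2$ by
\eqref{e-kernelrho}. Hence $N=1$. Now $|\gamma(x,y)|^2=\rho(x)\rho(y)$,
and the identity $G(\beta/2)=1$ says that $I_{d/2}=L_{d,d/2}$. By
Lieb's description of the optimizers, $\rho$ is of the form
\eqref{e-bubble}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Parts (i) and (ii) follow from Propositions~\ref{p-log} and
\ref{p-power}, because $R_s\ge0$. If equality holds in \eqref{e-log} or
\eqref{e-HLS}, the same propositions show that the corresponding
remainder vanishes, and Proposition~\ref{p-fixed} applies.

Conversely, let $N=1$ and let $\rho$ be given by \eqref{e-bubble}. The
quantities $I_s$ are invariant under translations and mass preserving
dilations of $\rho$. Therefore \eqref{e-sphere} gives $I_s=L_{d,s}$ for
all $s<d$. As $I_s$ is finite on both sides of $s=0$, we may
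differentiate under the integral sign at $s=0$. This gives equality in
\eqref{e-log}.

It remains to show optimality for a fixed $N$. Restrict the density
\eqref{e-bubble} to a ball of radius $r$ about $x_0$ and normalize it to
a probability density $\rho_r$. Take for $u_1,\dots,u_N$ translates of
$\sqrt{\rho_r}$ with disjoint supports, multiplied by a unit vector of
$\CC^q$. Then $|\gamma(x,y)|^2=\sum_j|u_j(x)|^2|u_j(y)|^2$. So each term
in \eqref{e-log} and \eqref{e-HLS} is $N$ times its value for the
single orbital $\sqrt{\rho_r}$. By dominated convergence these values
tend to those for \eqref{e-bubble} as $r\to\infty$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-riesz}]
The first inequality is trivial. For the second we may assume that
$J:=\int\rho^{1+s/d}\dd x$ is finite. The family
$\rho^{s/(2d)}f_{jl}$ is admissible, and the sum of its squared norms
is at most $J$ by Lemma~\ref{l-family}. For this family
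\eqref{e-kernelrho} gives
\[
h(\beta-s/2)=\frac{2X_v}{L_{d,s}}\,,\qquad
h(\beta)=\iint|\gamma(x,y)|^2(\rho(x)\rho(y))^{s/(2d)}\dd x\dd y\le J\,.
\]
In the last step we bounded the geometric mean of $\rho(x)^{s/d}$ and
$\rho(y)^{s/d}$ by the arithmetic mean and used \eqref{e-hole}.
Theorem~\ref{t-comparison} with $a=\beta-s/2$ and $b=\beta$ now yields
$2X_v\le L_{d,s}J$.

For the expansion we test with a single orbital of density
\eqref{e-bubble}. This gives
\[
2C^{(1)}_{d,s}\ge\varphi(s):=
\frac{\iint\rho(x)\rho(y)|x-y|^{-s}\dd x\dd y}
{\int\rho^{1+s/d}\dd x}\,.
\]
Both integrals are finite, and hence analytic in $s$, for $|s|<d/2$. We
have $\varphi(0)=1$, and $\varphi'(0)=A_d$ by the case of equality in
\eqref{e-log}. Thus $\varphi(s)$ and $L_{d,s}$ are both equal to
$1+A_ds+O(s^2)$.
\end{proof}

\section{Closing remarks and open questions}\label{s-outlook}

\subsubsection*{The auxiliary kernel in the plane}
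For $d=2$ the mechanism behind \eqref{e-log} can be written in closed
form. Here $z=\pi\sqrt{\rho(x)\rho(y)}\,|x-y|^2$ and
$\Gamma(1+w)/\Gamma(w)=w$, while the Fourier transform of $p_{1,1}$ is
$\int p_{1,1}(\nu)\ee^{i\nu t}\dd\nu=(1+|t|)\ee^{-|t|}$. On
$\Omega\times\Omega$ the contraction $\int p_{1,1}(\nu)U_\nu\dd\nu$
therefore has the kernel
\[
\sqrt{\rho(x)\rho(y)}\;\frac{-\log z}{\max\{1,z^2\}}\,.
\]
The fraction is at least $-\log z$. The two agree exactly for $z\le1$,
and these are the values of $z$ which occur for the densities
\eqref{e-bubble}.

\subsubsection*{Power law interactions}
For $s>0$ we have not proved that $C_{d,s}=C^{(1)}_{d,s}$. The
one-orbital problem is then no longer conformally invariant, and the
arithmetic-geometric mean step in the proof of Theorem~\ref{t-riesz}
causes a loss. For $d=3$, $s=1$ our bound is
$\frac12L_{3,1}=1.147\ldots$. It needs no computer, but it is weaker
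than the bound of \cite{Li26}, and the conjecture of \cite{PRSB14}
remains open. For electrons confined to a plane and interacting through
$|x|^{-1}$, Theorem~\ref{t-riesz} and the trial density
$\ee^{-\pi|x|^2}$ give
\[
1.666<\frac{3\pi}{4\sqrt2}\le C_{2,1}\le\sqrt\pi<1.773\,.
\]

\subsubsection*{Dimensions above eight}
The restriction $d\le8$ cannot be removed from Lemma~\ref{l-positive}.
Indeed, as $\epsilon\to0$ the function $F$ tends to one which behaves
like $w^{\beta-4}$ at infinity. For $\beta>4$ this is not decreasing,
so it is no limit of Laplace transforms of positive measures on
$[0,\infty[$. We do not know whether Theorem~\ref{t-main} holds for
$d\ge9$ and $N\ge2$.

\appendix
\section{Proof of Lemma~\ref{l-positive}}\label{s-appendix}

The function $F$ is analytic for $\re w>b$ and positive on
$]b,\infty[$. By Stirling's formula $F(c+i\nu)=O(|\nu|^{\beta-6})$,
which is integrable because $\beta\le4$.

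Recall that a smooth function $g$ is called completely monotone if
$(-1)^ng^{(n)}\ge0$ for all $n\ge0$. Bernstein's theorem
\cite[Theorem~1.4]{SSV12}, after a shift of the variable, states that a
completely monotone function on $]b,\infty[$ has the form
$\int_{[0,\infty[}\ee^{-wt}\,\mu(\mathrm dt)$ with a positive measure
$\mu$. We show that it applies to $F$.

For $w>b$ let
\[
g(w):=-\frac{F'(w)}{F(w)}
=\frac{2w}{w^2-a^2}+\frac{2w}{w^2-b^2}+\frac2{w+1/\epsilon}
-\big(\psi(w+\beta)-\psi(w)\big)\,.
\]
By Gauss's integral for the digamma function,
\[
\psi(w+\beta)-\psi(w)
=\int_0^\infty\ee^{-wt}\,\frac{1-\ee^{-\beta t}}{1-\ee^{-t}}\dd t\,.
\]
Consequently
\[
g(w)=\int_0^\infty\ee^{-wt}
\left(2\cosh at+2\cosh bt+2\ee^{-t/\epsilon}
-\frac{1-\ee^{-\beta t}}{1-\ee^{-t}}\right)\mathrm dt\,.
\]
Since $\beta\le4$, we have
\[
\frac{1-\ee^{-\beta t}}{1-\ee^{-t}}
\le1+\ee^{-t}+\ee^{-2t}+\ee^{-3t}\le4\le2\cosh at+2\cosh bt\,.
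\]
So the integrand is non-negative and $g$ is completely monotone. From
$-F'=gF$ and the Leibniz rule we get
\[
(-1)^{n+1}F^{(n+1)}
=\sum_{k=0}^n\binom nk\,(-1)^kg^{(k)}\,(-1)^{n-k}F^{(n-k)}\,.
\]
By induction on $n$, the function $F$ is completely monotone as well.

Hence $F(w)=\int\ee^{-wt}\mu(\mathrm dt)$ with $\mu\ge0$, first for
real $w>b$ and then, by analytic continuation, for $\re w>b$. In
particular
\[
F(c+i\nu)=\int\ee^{-i\nu t}\,\ee^{-ct}\mu(\mathrm dt)
\]
is the Fourier transform of a finite positive measure on $\RR$. Since
it is integrable, this measure has a continuous density, given by
$(2\pi)^{-1}\int F(c+i\nu)\ee^{i\nu t}\dd\nu$. The density is
non-negative at every $t\in\RR$, which is \eqref{e-positive}. \qed

\end{document}
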